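# The sharp form of the Caffarelli–Vasseur theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Caffarelli and Vasseur proved that solutions of $\partial_t\theta+v\cdot\nabla\theta+(-\Delta)^{1/2}\theta=0$ are Hölder continuous when $v$ is divergence free and bounded in BMO. We allow the mean oscillation $A_j$ of $v$ at scale $2^{-j}$ to tend to infinity. For regularly growing $A_j$, we show that a continuity estimate holds if and only if $\sum 1/(A_j\log A_j)=\infty$. For drifts of large BMO norm $A$, the optimal Hölder exponent is of order $1/(A\log A)$. The estimates extend to Besov drifts, which answers a question of Delgadino and Smith. Finally, the Caffarelli–Vasseur theorem is false without the divergence condition.

## 1. Introduction

Let $d\ge2$ and $\Lambda=(-\Delta)^{1/2}$. We consider
$$\partial_t\theta+v\cdot\nabla\theta+\Lambda^\sigma\theta=0\qquad\text{on }[0,1]\times\mathbb R^d, \tag{1}$$
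with $\sigma=1$ unless stated otherwise. As in [CV] and [DS], we prove a priori estimates. Drifts and solutions are *smooth*, meaning bounded together with all their derivatives. The constants depend only on the stated quantities, so the estimates pass to weak limits of smooth solutions.

### Previous results

Caffarelli and Vasseur [CV] proved a Hölder estimate for divergence-free $v\in L^\infty_t\mathrm{BMO}$. They deduced global regularity for the critical quasi-geostrophic equation. Later work includes the following.

* Kiselev and Nazarov [KN] gave a proof by duality. Maekawa and Miura [MM] and Chamorro and Menozzi [CM] treated scale-invariant Morrey–Campanato drifts. Potential estimates for BMO drifts are in [NNSW].
* For $1<\sigma<2$, Delgadino and Smith [DS] treated the critical spaces $L^q_t\mathrm{BMO}^{-\gamma}$. They asked whether their theorem extends to $L^q_tB^{-\gamma}_{\infty,\infty}$.
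* Silvestre [S] removed the divergence condition for bounded drifts. Vasilyev and Vigneron [VV] allowed BMO drifts whose divergence has a small negative part. General BMO drifts are covered by neither result.
* Silvestre, Vicol and Zlatoš [SVZ] showed that continuity can be lost when the drift is supercritical by a power. They showed the same for bounded drifts when the dissipation is weakened beyond an Osgood-type threshold.
* Logarithmically supercritical regularity is known for active scalars [DKV, DKSV, LX]. These results use the law that determines $v$ from $\theta$.

### New results

Let $\operatorname{mo}(v;r)$ be the supremum of $|B|^{-1}\int_B|v-v_B|$ over balls $B$ of radius $r$, where $v_B$ is the mean of $v$ on $B$. Thus $\|v\|_{\rm BMO}=\sup_r\operatorname{mo}(v;r)$. Let $S_j$ be the standard smooth cutoff to frequencies $|\xi|\le 2^j$, and let $\Delta_j=S_j-S_{j-1}$.

Call $(A_j)_{j\ge0}$ *admissible* if $2\le A_0\le A_1\le\cdots$ and $A_j/(j+1)^2$ is nonincreasing. Put
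$$E_k=\sum_{j=0}^k\frac1{A_j\log A_j}.$$
Our hypothesis on the drift is that, for all $t$,
$$\|\nabla S_0v(t)\|_\infty\le A_0,\qquad \|\Delta_jv(t)\|_\infty\le A_j\quad(j\ge1). \tag{H}$$
The kernels of $\nabla S_0$ and $\Delta_j$ are Schwartz functions of mean zero. Hence the bounds $\operatorname{mo}(v(t);2^{-j})\le A_j$, $j\geq 0$, imply (H) with $CA_j$ in place of $A_j$. This substitution changes $E_k$ only by a bounded factor.

**Theorem 1.** *There are $c,C>0$, depending only on $d$, with the following property. Let $(A_j)$ be admissible, and let $v$ be divergence free and satisfy (H). Then, for $0<t\le1$ and $k\ge0$,*
$$|\theta(t,x)-\theta(t,y)|\le C\,t^{-1/4}\|\theta(0)\|_\infty\,e^{-cE_k}\qquad\text{if }|x-y|\le2^{-k}.$$
*If also $\|S_0v\|_\infty\le A_0$, the same bound holds for $|\theta(t',x)-\theta(t,x)|$ when $0\le t'-t\le2^{-k}$.*

Data in $L^2$ are covered by the smoothing estimate (2) below. Corollary 8 is a local version.

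**Theorem 2 (sharpness).** *There are $c,C>0$ depending only on $d$, and a smooth datum $\theta_0$ with $|\theta_0|\le1$, with the following property. For every admissible $(A_j)$ and every $k\geq 0$ there is a smooth, time-independent, divergence-free $v$ such that $\operatorname{mo}(v;2^{-j})\le CA_j$ for all $j\ge0$, and*
$$\theta(1,2^{-k}e_1)-\theta(1,0)\ge c\,e^{-CE_k}.$$
*If $A_j\equiv A$, then $\|v\|_{\rm BMO}\le CA$.*

These two theorems have the following consequences.

1. **The exact threshold.** For admissible $(A_j)$, divergence-free drifts with $\operatorname{mo}(v;2^{-j})=O(A_j)$ yield an a priori modulus of continuity if and only if
$$\sum_j\frac1{A_j\log A_j}=\infty.$$
Mean oscillation $O(\log\frac1r)$ is allowed, and gives the modulus $(\log\log\frac1r)^{-c}$. Mean oscillation $O(\log\frac1r\,(\log\log\frac1r)^\eta)$ is not allowed for any $\eta>0$. In particular, the Osgood condition $\sum1/A_j=\infty$ is not sufficient.

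2. **Exponential integrability suffices for continuity.** If $\sup_{t,x}\int_{B_1(x)}e^{\lambda|v|}<\infty$ for some $\lambda>0$, Jensen's inequality gives $\operatorname{mo}(v;2^{-j})=O(j+1)$.

3. **The optimal exponent.** For large $A$, the best Hölder exponent valid for all divergence-free drifts with $\|v\|_{L^\infty_t \rm BMO}\le A$ lies between $c/(A\log A)$ and $C/(A\log A)$. The lower bound also holds in the larger class given by (H) with $A_j\equiv A$, which contains $L^\infty_tB^0_{\infty,\infty}$.

The next theorem answers the question in [DS].

**Theorem 3.** *Let $1\le\sigma<2$, $2\le q\le\infty$ and $\gamma=\sigma-1-\sigma/q$. Suppose that $\operatorname{div}v=0$ and*
$$\|S_0v\|_{L^q_tL^\infty_x}+\sup_{j\ge1}2^{-\gamma j}\|\Delta_jv\|_{L^q_tL^\infty_x}\le A,$$
*as is the case when $v$ is bounded in $L^q_tB^{-\gamma}_{\infty,\infty}$. Then*
$$\|\theta\|_{C^\alpha([1/2,1]\times\mathbb R^d)}\le C\|\theta(0)\|_2,$$
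*where $\alpha>0$ and $C$ depend only on $d,\sigma,q,A$.*

Finally, the theorems of [CV] and [S] have no common extension to all BMO drifts.

**Theorem 4.** *Let $\sigma=1$. There is $B=B(d)$ with the following property. Let $\theta$ solve (1) with an arbitrary smooth drift, and let $\eta>0$. Then there is a smooth drift $\tilde v$, not required to be divergence free, with $\sup_t\|\tilde v(t)\|_{\rm BMO}\le B$, whose solution $\tilde\theta$ with the same initial datum satisfies $\|\tilde\theta-\theta\|_\infty\le\eta$.*

Apply this to the solutions in Theorem 2 with $A_j=2(j+1)^2$. It follows that a BMO bound alone gives no modulus of continuity, even for a fixed smooth datum.

To my knowledge Theorems 1–4 are new. They concern the linear equation, and I make no claim about the supercritical quasi-geostrophic equation.

**Methods.** The positive results use duality as in [KN], Nash's moment and entropy functionals [N] (compare [MM]), and the weighted seminorm from Hairer and Mattingly's proof of Harris' theorem [HM]. The key step is a moment bound on time intervals of the optimal length $2^{-k}/(A_k\log A_k)$. Theorem 2 adds a logarithmic jet to the idea, from [SVZ], of compressing an odd solution by a hyperbolic flow. Theorem 4 uses perturbed test functions [E] and iterated homogenization, in the spirit of [AV].

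## 2. A moment bound

In Sections 2 and 3, $1\le\sigma<2$, all drifts are divergence free, and constants depend only on $d$ and $\sigma$. Everything applies equally on subintervals of $[0,1]$.

We use the standard facts that (1) preserves positivity and mass, contracts every $L^p$ norm, and satisfies
$$\|\theta(t)\|_\infty\le Ct^{-d/(\sigma p)}\|\theta(0)\|_p,\qquad 1\le p\le\infty, \tag{2}$$
with $C$ independent of the drift. Estimate (2) follows from the energy identity and Nash's inequality, by duality and interpolation.

For a time interval $I$ and $k\ge0$, define
$$\mathcal P_k(I)=\int_I\|\nabla S_kv\|_\infty\,dt+2^k\sum_{n\ge1}\|\Delta_{k+n}v\|_{L^2(I;L^\infty)}\min\{|I|,\,n2^{-\sigma(k+n)}\}^{1/2}.$$
Equation (1) is invariant under the scaling $\theta(R^\sigma t,Rx)$, $R^{\sigma-1}v(R^\sigma t,Rx)$. For $R=2^{-k}$ this scaling turns $\mathcal P_k$ into $\mathcal P_0$. Write $\langle z\rangle=(1+|z|^2)^{1/2}$.

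**Lemma 5.** *Let $0<\varepsilon\le1$, and let $b$ be a drift with $\mathcal P_0([0,\varepsilon])\le\frac1{10}$. Let $\dot X=S_0b(s,X)$, and let*
$$\partial_s\rho+b\cdot\nabla\rho+\Lambda^\sigma\rho=0,$$
*where $\rho(0)$ is a smooth probability density supported in $B_1(X(0))$. Then*
$$M(s):=\int\langle z-X(s)\rangle^{1/2}\rho(s,z)\,dz\le C_1\qquad(0\le s\le\varepsilon).$$

*Proof.* Let $\phi=\langle z-X(s)\rangle^{1/2}$. The functions $\nabla\phi$, $\nabla^2\phi$ and $\Lambda^\sigma\phi$ are bounded, and so is $b$. Testing with truncations of $\phi$ shows that $M^*=\sup_{[0,\varepsilon]}M$ is finite and that
$$M'=\int\big(S_0b(z)-S_0b(X)\big)\cdot\nabla\phi\,\rho-\int\rho\,\Lambda^\sigma\phi+\sum_{n\ge1}\int\Delta_nb\cdot\nabla\phi\,\rho .$$
We have $\Delta_nb=\psi_n*\Delta_nb$, where $\psi_n=2^{nd}\psi(2^n\cdot)$ and $\psi$ is a fixed even Schwartz function of mean zero. Therefore
$$M'\le\|\nabla S_0b\|_\infty M+C+\sum_{n\ge1}\|\Delta_nb\|_\infty m_n,\qquad m_n=\|\psi_n*(\rho\nabla\phi)\|_1. \tag{3}$$

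Let $D(s)=\|\sqrt{\rho(s)}\|^2_{\dot H^{\sigma/2}}$ and $\delta_hf=f(\cdot+h)-f$. By Cauchy–Schwarz and Plancherel,
$$\|\delta_h\rho\|_1\le2\|\delta_h\sqrt\rho\|_2\le C|h|^{\sigma/2}D^{1/2}.$$
Also $\|\delta_h(\rho\nabla\phi)\|_1\le C|h|+C\|\delta_h\rho\|_1$. Since $\psi$ has mean zero,
$$m_n\le C\min\{1,\;2^{-n}+2^{-\sigma n/2}D^{1/2}\}. \tag{4}$$

We bound $D$ using the entropy $H=\int\rho\log\rho$. By (2), $H(s)\le C+\frac d\sigma\log\frac1s$. The relative entropy of $\rho$ with respect to the probability density $c\langle z-X\rangle^{-d-1}$ is nonnegative, so Jensen's inequality gives $H\ge-C-2(d+1)\log M^*$.

Now test the equation with $\log(1+\rho/\lambda)$ and let $\lambda\downarrow0$. Fatou's lemma and the inequality $(p-p')(\log p-\log p')\ge4(\sqrt p-\sqrt{p'})^2$ give
$$c\int_{s_0}^\varepsilon D\,ds\le H(s_0)-H(\varepsilon)\le C\Big(1+\log\frac1{s_0}+\log M^*\Big)\qquad(0<s_0<\varepsilon).$$
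Take $s_0=2^{-\sigma n}$. Use the first bound in (4) for $s\le s_0$ and the second for $s>s_0$. Together with the trivial bound $\int_0^\varepsilon m_n^2\le C\varepsilon$, this yields
$$\int_0^\varepsilon m_n^2\,ds\le C(1+\log M^*)\min\{\varepsilon,\,n2^{-\sigma n}\}.$$
Integrating (3) and applying Cauchy–Schwarz in time, we obtain
$$M^*\le C+\tfrac1{10}M^*+C(1+\log M^*)^{1/2}.$$
Hence $M^*\le C_1$. ∎

## 3. Decay of oscillation

The gain in the next lemma is linear in the length $\varepsilon$ of the time step. This is needed for sharpness.

**Lemma 6.** *There is $\kappa\in(0,\frac1{13}]$ with the following property. Let $0<\varepsilon\le1$ and $\beta=\kappa\varepsilon$. Let $\theta$ solve (1) on $[0,\varepsilon]$, with $\mathcal P_0([0,\varepsilon])\le\frac1{10}$. If*
$$|\theta(0,x)-\theta(0,y)|\le1+\beta|x-y|^{1/2}\quad\text{for all }x,y,$$
*then*
$$|\theta(\varepsilon,x)-\theta(\varepsilon,y)|\le(1-\beta)\big(1+1.3\,\beta|x-y|^{1/2}\big)\quad\text{for all }x,y.$$

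*Proof.* Put $g(x)=\inf_y\{\theta(0,y)+\beta|x-y|^{1/2}\}$ and $f=\theta(0)-g$. Then $[g]_{C^{1/2}}\le\beta$ and $0\le f\le1$.

Fix $x,y$ and let $u=|x-y|^{1/2}$. Apply Lemma 5 with $b(s)=-v(\varepsilon-s)$ to the trajectories $X,Y$ starting at $x,y$, and to densities $\rho^x,\rho^y$ initially supported near $x,y$. Let $h=\rho^x-\rho^y$. By duality,
$$\int\theta(\varepsilon)h(0)=\int g\,h(\varepsilon)+\int f\,h(\varepsilon). \tag{5}$$
Gronwall's inequality gives $|X-Y|\le e^{1/10}|x-y|$. With Lemma 5, this gives
$$\Big|\int g\,h(\varepsilon)\Big|\le\beta(1.1\,u+2C_1).$$
Since $\int h=0$, we also have $|\int f\,h(\varepsilon)|\le\frac12\|h(\varepsilon)\|_1\le1$.

Let $u_0=10(2C_1+1)$. We claim that
$$\tfrac12\|h(\varepsilon)\|_1\le1-c_1\varepsilon\qquad\text{if }u\le u_0. \tag{6}$$
Testing the equation with increasing approximations of $\operatorname{sgn}h$ gives, in time-integrated form,
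$$\frac d{ds}\|h\|_1\le-c\iint\frac{(h(z)-h(z'))(\operatorname{sgn}h(z)-\operatorname{sgn}h(z'))}{|z-z'|^{d+\sigma}}\,dz\,dz'. \tag{7}$$
Let $B$ be the ball with centre $X(s)$ and radius $2u_0^2+64C_1^2$. By Lemma 5 and Chebyshev's inequality, each of $\rho^x,\rho^y$ has mass at most $\frac18$ outside $B$. As long as $\|h\|_1\ge1$, it follows that $\int_Bh_+\ge\frac38$ and $\int_Bh_-\ge\frac38$.

One of the sets $\{h\le0\}$, $\{h\ge0\}$ fills at least half of $B$. By symmetry, assume it is the first. The integrand in (7) is nonnegative, so we may restrict to $z\in B\cap\{h>0\}$ and $z'\in B\cap\{h\le0\}$. There the numerator is at least $h_+(z)$. Thus $\frac d{ds}\|h\|_1\le-c$ as long as $\|h\|_1\ge1$. This proves (6), with some $c_1\le\frac12$.

Let the initial densities tend to Dirac masses in (5). We obtain
$$|\theta(\varepsilon,x)-\theta(\varepsilon,y)|\le1-c_1\varepsilon\mathbf 1_{\{u\le u_0\}}+\beta(1.1\,u+2C_1).$$
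Choose $\kappa=\min\{\frac1{13},\frac{c_1}{2C_1+1}\}$. In both cases $u\le u_0$ and $u>u_0$, the right side is at most $1-\beta+1.2\,\beta u$. This is at most $(1-\beta)(1+1.3\,\beta u)$. ∎

**Proposition 7.** *Let $k_0\geq0$. For $k\ge k_0$ let $\varepsilon_k\in(0,1]$ satisfy $\varepsilon_{k+1}\ge0.95\,\varepsilon_k$, and put $\tau_k=\varepsilon_k2^{-\sigma k}$. Suppose that $\mathcal P_k(I)\le\frac1{10}$ whenever $k\ge k_0$ and $|I|\le\tau_k$. Then, for $k\ge k_0$ and $0<t\le1$, the quantity*
$$C\,t^{-1/4}\|\theta(0)\|_\infty\exp\Big(-\kappa\sum_{j=k_0}^{k-1}\varepsilon_j\Big) \tag{8}$$
*bounds both of the following:*

(a) $|\theta(t,x)-\theta(t,y)|$, *if* $|x-y|\le2^{-k}$;

(b) $|\theta(t',x)-\theta(t,x)|$, *if* $0\le t'-t\le\tau_k$ *and* $\int_t^{t'}\|S_kv\|_\infty\,ds\le2^{-k}$.

*Proof.* Define
$$N_k(t)=\sup_{x,y}\frac{|\theta(t,x)-\theta(t,y)|}{1+\kappa\varepsilon_k(2^k|x-y|)^{1/2}}\le2\|\theta(0)\|_\infty.$$
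Since $\sqrt2\,\varepsilon_{k+1}\ge1.3\,\varepsilon_k$, the rescaled Lemma 6 gives
$$N_{k+1}(t)\le e^{-\kappa\varepsilon_k}N_k(t-\tau_k)\qquad(t\ge\tau_k).$$
Let $k_1$ be the least integer $\ge k_0$ with $2^{1-k_1}\le t$. Then $\sum_{j\ge k_1}\tau_j\le t$, so we can iterate down to the index $k_1$. If $k\le k_1$, we use the trivial bound instead. In either case at most $2+\log_2(1/t)$ terms of the sum in (8) are omitted. Since $\kappa\le\frac1{13}$, these cost a factor at most $Ct^{-1/4}$. So (8) bounds $N_k(t)$, and (a) follows.

For (b), apply duality and the rescaled Lemma 5 on $[t,t']$, with initial densities tending to the Dirac mass at $x$. This gives
$$|\theta(t',x)-\theta(t,X)|\le(1+C_1)N_k(t),$$
where $X$ is the endpoint of the backward trajectory of $S_kv$ from $(t',x)$. By hypothesis $|X-x|\le2^{-k}$, so (a) finishes the proof. ∎

## 4. Proofs of the regularity theorems

### Proof of Theorem 1

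Let $\delta\in(0,\frac12]$ be a constant to be chosen, and set
$$\varepsilon_k=\frac{\delta}{A_k\log A_k},\qquad k_0=200+\lceil\log A_0\rceil.$$
For $k\ge k_0$, admissibility gives
$$A_{k+1}\le1.01A_k,\qquad \log A_k\le3k,\qquad A_{k+n}\le A_k(1+n/k)^2.$$
In particular $\varepsilon_{k+1}\ge0.95\,\varepsilon_k$.

Bernstein's inequality gives $\|\nabla S_kv\|_\infty\le C2^kA_k$. So for $|I|\le\varepsilon_k2^{-k}$,
$$\mathcal P_k(I)\le C\varepsilon_kA_k+A_k\sum_{n\ge1}(1+n/k)^2\min\{\varepsilon_k,\,(\varepsilon_kn2^{-n})^{1/2}\}.$$
Split the sum at $n_0=\lceil2\log_2(1/\varepsilon_k)\rceil$. The terms with $n>n_0$ add up to at most $C\varepsilon_k^{1/2}2^{-n_0/4}\le C\varepsilon_k$. For the remaining terms, note that $n_0\le C\log(1/\delta)\log A_k$, and hence $n_0/k\le C\log(1/\delta)$. Therefore
$$\mathcal P_k(I)\le C\varepsilon_kA_k\log A_k\,\log^3(1/\delta)=C\delta\log^3(1/\delta).$$
Fix $\delta=\delta(d)$ so that this is at most $\frac1{10}$.

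We have $E_{k_0}\le(k_0+1)/(A_0\log A_0)\le C$. So the spatial estimate is trivial for $k<k_0$. For $k\ge k_0$ we have $\sum_{j=k_0}^{k-1}\varepsilon_j\ge\delta E_k-C$, and the estimate follows from Proposition 7(a).

Suppose also that $\|S_0v\|_\infty\le A_0$. Then $\|S_lv\|_\infty\le(l+1)A_l$. Since $A_l\le e^{3l}$ for $l\ge k_0$, there is an integer $m=m(d)$ such that Proposition 7(b) applies at index $l\geq k_0$ whenever $t'-t\le2^{-ml}$. Given $k$, take $l=\lfloor k/m\rfloor$. The summands of $E_k$ are nonincreasing, so $E_k\le mE_l$. This gives the estimate in time, the case $l<k_0$ again being trivial. ∎

### Proof of Theorem 3

Let $|I|\le\varepsilon2^{-\sigma k}$. Note that $1+\gamma=\sigma(1-1/q)>0$. The inequalities of Bernstein and Hölder give
$$\mathcal P_k(I)\le CA\varepsilon^{1-1/q}+A\varepsilon^{1/2-1/q}\sum_{n\ge1}2^{\gamma n}\min\{\varepsilon,\,n2^{-\sigma n}\}^{1/2}.$$
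The right side is independent of $k$. Since $\gamma\le\sigma-1<\sigma/2$, it tends to $0$ with $\varepsilon$, by dominated convergence. So Proposition 7 applies with $k_0=0$ and a constant sequence $\varepsilon_k$.

Moreover $\int_t^{t'}\|S_kv\|_\infty\,ds\le CA2^k(t'-t)^{1/2}$. Hence part (b) applies when $t'-t\le c2^{-4k}$. We apply the proposition from the initial time $\frac14$, and bound $\|\theta(\frac14)\|_\infty$ by (2). ∎

### A local version

**Corollary 8.** *Let $\sigma=1$, let $(A_j)$ be admissible, and let $\operatorname{div}v=0$. Suppose that, for all $t$, $\|v(t)\|_{L^{2d}(B_6)}\le A_0$, and that $v(t)$ has mean oscillation at most $A_j$ on every ball of radius $2^{-j}$, $j\geq0$, centred in $B_5$. Then, on $[\frac12,1]\times B_1$,*
$$|\theta(t,x)-\theta(t',y)|\le CA_0\|\theta\|_\infty e^{-cE_k}\qquad\text{if }|t-t'|+|x-y|\le2^{-k}.$$

*Proof.* We first extend the drift. Take $\chi\in C_c^\infty(B_4)$ with $\chi=1$ on $B_3$. On the balls in the hypothesis, $|v_B|\le C2^{j/2}A_0$. Hence $\operatorname{mo}(\chi v;2^{-j})\le CA_j$.

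Let $\mathbb P$ be the Leray projection. It is bounded in $L^\infty$ on each dyadic block, and $S_0\mathbb P$ maps $L^1$ to $W^{1,\infty}$. So $\mathbb P(\chi v)$ satisfies all the hypotheses of Theorem 1 with $CA_j$.

The difference $\chi v-\mathbb P(\chi v)=\nabla\Delta^{-1}(v\cdot\nabla\chi)$ is divergence free in $B_3$. On $B_{5/2}$, it and each of its derivatives are $O(A_0)$. By the Poincaré lemma it is the divergence of an antisymmetric matrix field there. Cut this matrix field off outside $B_2$ and add its divergence to $\mathbb P(\chi v)$. The result $\tilde v$ equals $v$ on $B_2$ and satisfies the hypotheses of Theorem 1 with $CA_j$.

Now take $\zeta\in C_c^\infty(B_2)$ with $\zeta=1$ on $B_1$. Then $\zeta\theta$ solves the equation with drift $\tilde v$ and source
$$F=\theta\,v\cdot\nabla\zeta+[\Lambda,\zeta]\theta .$$
We have $\|F(s)\|_{2d}\le CA_0\|\theta\|_\infty$. Indeed, Calderón's commutator theorem says that $[\Lambda,\zeta]$ is bounded on $L^{2d}$, which handles $\chi\theta$. The contribution of $(1-\chi)\theta$ is bounded and supported in $B_2$.

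Let $t\le t'$ and use Duhamel's formula. Theorem 1 applies directly to the initial datum. By (2) and Theorem 1, the source at a time $s<t$ contributes at most $C(t-s)^{-3/4}\|F(s)\|_{2d}\,e^{-cE_k}$ to the increment, and this is integrable in $s$. By (2), the times $s\in[t,t']$ contribute at most $C2^{-k/2}\sup_s\|F(s)\|_{2d}$ in total. Finally, $2^{-k/2}\le Ce^{-cE_k}$. ∎

## 5. Proof of Theorem 2

It suffices to treat $d=2$, since the example can be extended constantly in the other variables. We use polar coordinates $(r,\varphi)$ and write $\bar x=(-x_1,x_2)$. All constants in this section are absolute.

**Step 1: the drift.** Interpolate $j\mapsto\log_2A_{\max(j,10)}$, $j\in\mathbb Z$, linearly. By admissibility the slopes lie in $[0,\frac12]$. Mollify at unit scale to obtain a function $\lambda$, and set $a(r)=2^{\lambda(\log_2(1/r))}$. Then $a\ge2$, the function $a$ is constant for $r\ge1$, and
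$$a(2^{-j})\asymp A_j,\qquad 0\le-ra'\le a/2,\qquad r^2|a''|\le Ca.$$

Let $\ell_0=2^{-k-1}$ and $\delta=\frac1{10}a(\ell_0)^{-1/2}$. Put $L(\varphi)=-\frac12\log(\varphi^2+\delta^2)$. On $[-\frac\pi2,\frac\pi2]$, let $g$ be $\varphi L(\varphi)$ times a fixed even cutoff that equals $1$ on $[-\frac1{10},\frac1{10}]$ and is supported in $(-1,1)$. Extend $g$ with period $\pi$. Uniformly in $\delta$,
$$|g|\le C,\qquad |g'|+|g''|\le C/|\sin\varphi|. \tag{9}$$
For $|\varphi|\le\frac1{10}$ we have $L\ge\frac32$, and so
$$g'\ge L-1\ge L/3,\qquad \varphi g\ge\varphi^2. \tag{10}$$

Let $\tilde a(r)=a(r)\zeta(r/\ell_0)$, where $\zeta$ is smooth, vanishes on $[0,\frac12]$, and equals $1$ on $[1,\infty)$. With an absolute constant $K$ fixed in Step 3, define
$$b=K\big[\tilde a\,g'\,e_r-(r\tilde a)'g\,e_\varphi\big],\qquad v=-b.$$
This field is smooth and divergence free. It is equivariant under reflection in each coordinate axis.

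**Step 2: mean oscillation.** By (9) and the monotonicity of $a$,
$$|\nabla b|\le C\,a(|x_2|)/|x_2|,\qquad |b_2|\le C\,a(|x_2|).$$
Also $b_1$ is even in $x_2$.

Consider a ball $B_R(z)$, where we may assume $z_2\ge0$, and let $z^*=z+2Re_2$. For $x\in B_R(z)$, integrate $\nabla b_1$ from $(x_1,|x_2|)$ vertically to the height of $z^*$, and then horizontally to $z^*$. Using $a(s)\le a(R)\max(1,R/s)^{1/2}$, we find
$$|b_1(x)-b_1(z^*)|+|b_2(x)|\le C\,a(R)\,(1+R/|x_2|)^{3/4}.$$
Averaging over the ball gives $\operatorname{mo}(v;R)\le Ca(R)$ for every $R>0$, as required.

**Step 3: a subsolution.** Define
$$\alpha(r)=\frac1{4(1+r)\,a(r)\log a(r)}\le\frac12,\qquad \omega(r)=\exp\Big(-\int_r^\infty\alpha(s)\frac{ds}s\Big)\le1.$$
Then $\omega(2^{-k})\ge ce^{-CE_k}$. Let $\ell(t)=\ell_0+1-t$. In the half-plane $x_1>0$, put
$$H=1-100\varphi^2-\ell(t)/r,\qquad w=\omega(r)H_+.$$
Extend $w$ to $\mathbb R^2$ as an odd function of $x_1$.

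Fix a point with $x_1>0$ and $w>0$. There $|\varphi|<\frac1{10}$, $r>\ell\geq\ell_0$, and $\partial_tw=\omega/r$.

On $B_{r/4}(x)$ we have $w\ge\omega H$, with equality at $x$, and $|\nabla^2(\omega H)|\le C\omega(r)/r^2$. On all of $\mathbb R^2$ we have $|w(y)|\le\omega(r)\max(1,|y|/r)^{1/2}$. The singular integral formula for $\Lambda$ therefore gives
$$\Lambda w(x)\le C_2\,\omega/r,$$
with $C_2$ independent of $K$.

For the drift term we use (10), $(ra)'\ge a/2$ and $\alpha\le1$:
$$b\cdot\nabla w=\frac{K\omega}r\Big[ag'\Big(\alpha H+\frac\ell r\Big)+200(ra)'\varphi g\Big]\ge\frac{K\omega}r\Big[\frac{aL\alpha}3(1-100\varphi^2)+100a\varphi^2\Big].$$
Both terms in the last bracket are nonnegative. We distinguish three cases.

* If $a\varphi^2\ge\frac1{400}$, the bracket is at least $\frac14$.
* If $a\varphi^2<\frac1{400}$ and $r\le4$, then $1-100\varphi^2\ge\frac34$ and $\varphi^2+\delta^2\le1/a$. So $L\ge\frac12\log a$, and the bracket is at least $\frac1{32(1+r)}\ge\frac1{160}$.
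* If $a\varphi^2<\frac1{400}$ and $r>4$, then $H\ge\frac14$, so $w\ge\omega/r$.

In all cases $b\cdot\nabla w+Kw\ge K\omega/(160r)$. Choose $K=160(C_2+1)$. Then
$$(\partial_t+v\cdot\nabla+\Lambda)(e^{-Kt}w)\le0\qquad\text{on }\{x_1>0,\ w>0\}. \tag{11}$$

**Step 4: comparison.** We use the following maximum principle. Let $Z$ be bounded, continuous and odd in $x_1$, with $Z(0)\le0$ for $x_1>0$. Suppose that $Z$ is locally smooth and a subsolution on $\{x_1>0,\ Z>0\}$. Then $Z\le0$ for $x_1>0$.

To see this, let $U=Z_+\mathbf 1_{\{x_1>0\}}$. We have $|x-y|\le|x-\bar y|$ when $x_1,y_1>0$, so $\Lambda U\le\Lambda Z$ wherever $U>0$. Thus $U$ is a subsolution wherever it is positive. Comparison with the strict supersolutions $\eta(\langle x\rangle^{1/2}+C_vt)$, $\eta>0$, gives $U=0$.

Let $\theta_0$ be a smooth, odd, nondecreasing function of $x_1$ that equals $1$ for $x_1\ge\frac12$. The solution $\theta$ is odd in $x_1$. Taking $Z=-\theta$ shows that $\theta\ge0$ for $x_1>0$.

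Next take $Z=e^{-Kt}w-\theta$. In the right half-plane, $Z>0$ forces $w>0$, so (11) applies. Also $w(0)\le1$, and $w(0)>0$ only where $x_1>\frac12$. Hence $Z(0)\le0$ for $x_1>0$, and we conclude that $\theta\ge e^{-Kt}w$ there.

At $t=1$ and $x=2^{-k}e_1$ we have $H=\frac12$. Since $\theta(1,0)=0$,
$$\theta(1,2^{-k}e_1)-\theta(1,0)\ge\tfrac12e^{-K}\omega(2^{-k})\ge ce^{-CE_k}.\qquad∎$$

**Remark.** If $\sup_kE_k<\infty$, then $\omega(0+)>0$. As $k\to\infty$, the drifts converge in $L^1_{\rm loc}$, and a subsequence of the solutions converges weak-$*$. The limit is an odd bounded weak solution that obeys the same lower bound with $\ell_0=0$. So a single drift produces a discontinuity at $(t,x)=(1,0)$ from smooth data.

## 6. Proof of Theorem 4

The idea is that a compressible drift of size $N/2$ can hold the diffusing particle on thin layers where a function of BMO norm $O(1)$ has size $N$. A drift of size $N$ can therefore be traded for one of size $N/2$, and we iterate this.

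For a $2\pi$-periodic function $f$, let $\overline f$ denote its mean.

**Lemma 9.** *There are absolute constants $c_0,C>0$ such that for every $N\ge4$ there exist smooth $2\pi$-periodic functions $T$, $J\ge0$, $\chi_1$, $\chi_2$ on $\mathbb R$ with*
$$|T|\le N/2,\qquad N\|J\|_{\rm BMO}\le C,\qquad N\overline J\le Ce^{-c_0N},$$
$$T\chi_1'+\Lambda\chi_1=1-J,\qquad T\chi_2'+\Lambda\chi_2=-T.$$

*Proof.* Let $\beta=1-2/N\in[\frac12,1)$ and $0<\varrho<1$. Define real functions $\mu,\nu$ by
$$\mu+i\nu=(1-\varrho e^{iy})^{-\beta}=\sum_{n\ge0}a_n\varrho^ne^{iny},\qquad a_n=\frac{\Gamma(n+\beta)}{\Gamma(\beta)\,n!}.$$
Here $a_n\ge cn^{\beta-1}$ for $n\ge1$. The argument of $\mu+i\nu$ is at most $\beta\pi/2$ in absolute value. So $\mu>0$, and $T=\nu/\mu$ satisfies $|T|\le\cot(\pi/N)\le N/2$. The series shows that
$$\overline\mu=1,\qquad \overline{T\mu}=0,\qquad \Lambda\mu=\nu'=(T\mu)'.$$

The operator $T\partial_y+\Lambda$ on the circle is elliptic, with symbol $iT\xi+|\xi|$. Scaling $T$ to zero shows that it has index zero. By the maximum principle, its kernel consists of the constants. Its cokernel is therefore spanned by $\mu$. Thus $T\chi'+\Lambda\chi=f$ has a smooth solution for every smooth $f$ with $\overline{f\mu}=0$. This gives $\chi_2$. It also gives $\chi_1$, once we find a suitable $J$ with $\overline{J\mu}=1$.

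Let
$$J_0=-\log|1-\varrho e^{iy}|=\sum_{n\ge1}\frac{\varrho^n}n\cos ny.$$
This is the conjugate of a function bounded by $\pi/2$, so $\|J_0\|_{\rm BMO}\le C$. Also $J_0\le\log(C/|y|)$ on $[-\pi,\pi]$. Since $\sum n^{\beta-2}\ge N/2$, we can fix $\varrho$ so close to $1$ that
$$\overline{J_0\mu}=\frac12\sum_{n\ge1}\frac{a_n\varrho^{2n}}n\ge2c_0N.$$
Take a smooth $1$-Lipschitz function $h$ with $s_+\le h(s)\le(s+1)_+$, and put $J_1=h(J_0-c_0N)$. Then
$$\|J_1\|_{\rm BMO}\le C,\qquad \overline{J_1}\le Ce^{-c_0N},\qquad \overline{J_1\mu}\ge c_0N.$$
Set $J=J_1/\overline{J_1\mu}$. ∎

For the rest of the section we allow drifts that are smooth on each interval of a finite partition of $[0,1]$. We write $\|Q\|_*=\sup_t\|Q(t)\|_{\rm BMO}$.

**Lemma 10.** *Let $i\ne l$, and let $\theta$ solve (1) with drift $U+Ve_i$, where $V$ is scalar, $|V|\le N$ and $N\ge4$. Let $Q$ be any piecewise smooth field, and let $\eta>0$. Then there are a field $P$ and a scalar $V'$ with $|V'|\le N/2$ such that:*

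(a) *the solution with drift $U+P+V'e_l$ and datum $\theta(0)$ is uniformly within $\eta$ of $\theta$;*

(b) $\|Q+P\|_*\le\max\{C_3,\ \|Q\|_*+C_3e^{-c_0N}\}$, *where $C_3$ depends only on $d$.*

*Proof.* Partition $[0,1]$ into intervals $[t_p,t_{p+1}]$ of length at most $\delta$ on which the given fields are smooth. On each interval put
$$\xi(t,x)=x_l-\int_{t_p}^tU_l(s,x)\,ds.$$
Then $\nabla\xi=e_l+O(\delta)$ and $\partial_t\xi+U\cdot\nabla\xi=O(\delta)$. Define
$$P=V\,J(\xi/\varepsilon)\,e_i,\qquad V'=T(\xi/\varepsilon),\qquad \mathcal L=\partial_t+(U+P+V'e_l)\cdot\nabla+\Lambda.$$
Below, the constants in $O(\delta)$ may depend on $U,V,\theta,N$, but not on $\delta$ or $\varepsilon$. The symbol $o(1)$ denotes a quantity that tends to zero uniformly in $(t,x)$ as $\varepsilon\to0$ with $\delta$ fixed.

(a) Let $f(t,x)$ be smooth and let $\chi$ be smooth and periodic. By scaling,
$$\Lambda[\varepsilon f\chi(\xi/\varepsilon)](x)=\Lambda G(0),\qquad G(z)=f(x+\varepsilon z)\,\chi\big(\xi(x+\varepsilon z)/\varepsilon\big).$$
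The functions $G$ are bounded in $C^2$. On bounded sets of $z$, they differ by $o(1)$ from $f(x)\chi(\xi(x)/\varepsilon+\nabla\xi(x)\cdot z)$. The second-difference formula for $\Lambda$ then gives
$$\Lambda[\varepsilon f\chi(\xi/\varepsilon)]=f\,|\nabla\xi|\,(\Lambda\chi)(\xi/\varepsilon)+o(1).$$
Since $i\ne l$, we have $P\cdot\nabla\xi=O(\delta)$. It follows that
$$\mathcal L[\varepsilon f\chi(\xi/\varepsilon)]=f\,(T\chi'+\Lambda\chi)(\xi/\varepsilon)+O(\delta)+o(1).$$
On the other hand,
$$\mathcal L\theta=\big(J(\xi/\varepsilon)-1\big)V\partial_i\theta+T(\xi/\varepsilon)\,\partial_l\theta.$$
By Lemma 9, the corrected function
$$\theta^\sharp=\theta+\varepsilon\chi_1(\xi/\varepsilon)\,V\partial_i\theta+\varepsilon\chi_2(\xi/\varepsilon)\,\partial_l\theta$$
satisfies $\mathcal L\theta^\sharp=O(\delta)+o(1)$ and $\theta^\sharp-\theta=o(1)$. Apply the maximum principle successively on the intervals of the partition. The new solution differs from $\theta$ by $O(\delta)+o(1)$. We choose $\delta$ small and then $\varepsilon$ small.

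(b) We may assume $\frac12\le\partial_l\xi\le2$. Consider first a ball of radius at least $\varepsilon$. Integrating along lines parallel to $e_l$ shows that the mean of $|P|$ on this ball is at most $CN\overline J\le Ce^{-c_0N}$. So the mean oscillation of $Q+P$ there is at most $\|Q\|_*+Ce^{-c_0N}$.

Now consider a ball of radius at most $\varepsilon$, centred at $x_0$. There $Q$ is constant up to $o(1)$, and
$$P=V(x_0)\,J\Big(\frac{\xi(x_0)+\nabla\xi(x_0)\cdot(x-x_0)}\varepsilon\Big)e_i+o(1).$$
So the mean oscillation of $Q+P$ is at most $CN\|J\|_{\rm BMO}+o(1)$. This is at most $C_3$ for small $\varepsilon$. ∎

**Proof of Theorem 4.** We write the current drift as $Q$ plus a remainder, where $Q$ is the sum of the fields $P$ produced so far. Initially $Q=0$.

First apply Lemma 10 to the components $i=2,\dots,d$ of the remainder, each time with $l=1$ and $N$ large enough. The drift becomes $Q+Ve_1$, with $|V|\le2^n$ for some $n\ge2$.

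Next apply Lemma 10 with $U=Q$ and $N=2^n,2^{n-1},\dots,4$, alternating between $(i,l)=(1,2)$ and $(i,l)=(2,1)$. At the end the remainder is bounded by $2$, and by (b),
$$\|Q\|_*\le C_3\Big(d+\sum_{m\ge2}e^{-c_02^m}\Big).$$
This bound depends only on $d$. We choose the errors in (a) so that they sum to at most $\eta/2$.

Finally, mollify the drift in time. This preserves the BMO bound and changes the drift by an arbitrarily small amount in $L^1_tL^\infty_x$. The solution before mollification has bounded gradient, so by the maximum principle we can make it change by at most $\eta/2$. ∎
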